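\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\makeatletter
\renewcommand\subsection{\@startsection{subsection}{2}{\z@}%
 {-3.25ex\@plus -1ex \@minus -.2ex}{-0.01mm}{\normalfont\large\bfseries}}
\makeatother

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\PP{{\mathbb P}}
\def\B{{\bf B}}\def\Bs{{\bf B}^*}
\def\g{\mathfrak g}\def\n{\mathfrak n}
\def\ba{{\bf a}}\def\bd{{\bf d}}\def\bs{{\bf s}}\def\bi{{\bf i}}\def\bj{{\bf j}}
\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\type}{type}

\title{\bf Imaginary vectors and rigid modules\\ over preprojective algebras}
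\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Let $\g$ be a symmetric Kac-Moody algebra, for instance a simple Lie algebra of
type $A$, $D$ or $E$. We prove that a vector of the dual canonical basis of
$U_q(\n)$ is imaginary if and only if the corresponding component of Lusztig's
nilpotent variety has no open orbit. This establishes a conjecture of
Geiss-Schr\"oer and Lapid-M\'{\i}nguez. We also obtain the open orbit conjecture
of Geiss, Leclerc and Schr\"oer. For symmetrizable $\g$, we determine the basis
vectors all of whose powers lie in the basis. The main step is to show that the
basis vectors have pairwise distinct leading monomials for every monomial order.
\end{abstract}

\section{Introduction}

Let $\g$ be a symmetrizable Kac-Moody algebra, with simple roots
$\alpha_i\ (i\in I)$ and an invariant form for which the $(\alpha_i,\alpha_i)$
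are positive even integers. We call $\g$ symmetric if they all equal $2$.
Let $U_q(\n)$ be the positive part of $U_q(\g)$, with generators $e_i$,
canonical basis $\B$ and Kashiwara's scalar product \cite{K,L2}. The dual basis
of $\B$ is denoted by $\Bs$. A vector $b\in\Bs$ is called {\em real} or
{\em imaginary} according as $b^2$ does or does not lie in $q^\Z\Bs$.

These terms are due to Leclerc \cite{Le}. He refuted a conjecture of Berenstein
and Zelevinsky \cite{BZ} by finding an imaginary vector in every finite type
other than $A_1,\ldots,A_4$ and $B_2$. Infinite families have been constructed
since, in particular by Brito and Chari \cite{BC} and by Lee and Park \cite{LP}.
Sakamoto \cite{S} has classified the real simple objects in monoidal
categorifications of acyclic cluster algebras. Our aim is to determine all
imaginary vectors.

For symmetric $\g$, the vectors $b\in\Bs$ are in bijection with the irreducible
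components $Z_b$ of the varieties of nilpotent modules over the preprojective
algebra \cite{L1,KS}. A module $x$ is {\em rigid} if $\Ext^1(x,x)=0$. A component
is rigid if it contains a rigid module or, equivalently, an open orbit.

\begin{theorem}\label{TH1}
Let $\g$ be symmetric. A vector $b\in\Bs$ is real if and only if $Z_b$ is rigid.
\end{theorem}

Geiss and Schr\"oer conjectured that rigid components give real vectors
\cite[Conjecture 5.3]{GS}. Lapid and M\'{\i}nguez conjectured the equivalence in
type $A$, and proved it for regular multisegments \cite{LM1} and then for
multisegments without repeated segments \cite{LM2}. Droschl \cite{D} has just
shown, using vanishing cycles, that every rigid component of type $A$ gives a
real vector. To our knowledge the converse was open already in type $A$, and
both implications were open in general for types $D$ and $E$. Our proof is
independent of these works.

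The two conditions are linked by a third one, which is numerical. Given a word
$\bi=(i_1,\ldots,i_r)$ over $I$, we put
$e^{(\ba)}=e_{i_1}^{(a_1)}\cdots e_{i_r}^{(a_r)}$ for $\ba\in\N^r$, and
\[
S(u)=\{\ba\in\N^r\mid (u,e^{(\ba)})\ne0\}\qquad(u\in U_q(\n)).
\]
We equip $\Z^r$ with the bilinear form
\[
\chi(\ba,\ba')=\frac12\sum_k(\alpha_{i_k},\alpha_{i_k})\,a_ka'_k
+\sum_{k<l}(\alpha_{i_k},\alpha_{i_l})\,a_ka'_l .
\]
The word $\bi$ is {\em long} for a weight $\nu$ if it is a concatenation
$\bj\bj$, where $\bj$ contains every word of weight $\nu$ as a subsequence.
When $\g$ is not symmetric, $Z_b$ is defined by unfolding (see \ref{FOLD}).

\begin{theorem}\label{TH2}
Let $\g$ be symmetrizable, $b\in\Bs$ of weight $\nu$, and $\bi$ long for $\nu$.
Let $\bs$ be the lexicographically largest element of $S(b)$. The following are
equivalent:
\begin{itemize}
\item[\rm(a)] $b^n\in q^\Z\Bs$ for all $n\ge1$;
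\item[\rm(b)] $\chi(\ba,\bs)<(\nu,\nu)/2$ for every $\ba\in S(b)$ other than $\bs$;
\item[\rm(c)] $Z_b$ is rigid.
\end{itemize}
\end{theorem}

For symmetric $\g$, a real vector satisfies (a) by a theorem of Kang, Kashiwara,
Kim and Oh \cite{KKKO1}, so Theorem~\ref{TH1} follows. We have not been able to
prove that real vectors satisfy (a) in the other types. There, we show that $b$
is real when $Z_b$ is rigid, and that otherwise some power of $b$ lies outside
$q^\Z\Bs$, but not that the square does.

Theorem~\ref{TH2} rests on the following property of $\Bs$. By an {\em order} on
$\Z^r$ we mean a total order compatible with addition. We write $T(x)$ for the
set of types of the flags of a module $x$ (see \ref{FLAGS}).

\begin{theorem}\label{TH3}
Let $\g$ be symmetric, and choose any word $\bi$ and any order on $\Z^r$.
\begin{itemize}
\item[\rm(i)] The elements $\ba=\max S(b)$, for $b\in\Bs$ with $S(b)\ne\emptyset$,
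are pairwise distinct, and $(b,e^{(\ba)})=1$.
\item[\rm(ii)] For $x$ generic in $Z_b$, the sets $S(b)$ and $T(x)$ have the same
convex hull.
\end{itemize}
\end{theorem}

For the lexicographic order, (i) is the familiar string parametrization. Its
analogue for theta functions is the valuative independence theorem of Cheung,
Magee, Mandel and Muller \cite{CMMM}. An equality of Newton polytopes like (ii)
has been conjectured by Fei for bases of cluster algebras \cite{Fe}.

Sections~\ref{SECT2} and~\ref{SECT3} contain the proof of Theorem~\ref{TH3}.
In Section~\ref{SECT4} we read off rigidity from the set $T(x)$.
Theorems~\ref{TH1} and~\ref{TH2} are proved in Section~\ref{SECT5}, and
Section~\ref{SECT6} gives some consequences.

\section{Flags of maximal type}\label{SECT2}

\subsection{}
Let $\g$ be symmetric. Its graph has $-(\alpha_i,\alpha_j)$ edges between
$i\ne j$. Each edge gives two opposite arrows $h:h'\to h''$ and $\bar h$, and we
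fix signs $\varepsilon(h)=-\varepsilon(\bar h)$. For an $I$-graded complex vector
space $V$ of dimension $\nu=\sum_i(\dim V_i)\alpha_i$, put
\[
G_V=\prod_iGL(V_i),\qquad E_V=\bigoplus_h\Hom(V_{h'},V_{h''}),\qquad
\mu(x)=\sum_h\varepsilon(h)\,x_hx_{\bar h}.
\]
The nilpotent $x\in E_V$ with $\mu(x)=0$ form a variety $\Lambda_V$ of pure
dimension $\frac12\dim E_V$ \cite[\S12]{L1}. Its points will simply be called
{\em modules}. For modules $x,y$ of dimensions $\nu,\nu'$, one has
\cite[Lemma 1]{CB2}
\begin{equation}\label{CB}
\dim\Ext^1(x,y)=\dim\Hom(x,y)+\dim\Hom(y,x)-(\nu,\nu').
\end{equation}
In particular, $x$ is rigid if and only if its orbit has dimension
$\frac12\dim E_V$.

\subsection{}\label{FLAGS}
Fix a word $\bi$ and an order on $\Z^r$. A {\em flag} of {\em type} $\ba$ in $V$
is a chain of graded subspaces $V=F_0\supset F_1\supset\cdots\supset F_r=0$ with
$F_{k-1}/F_k$ of dimension $a_k\alpha_{i_k}$. It is a flag {\em of} $x\in E_V$ if
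every $F_k$ is $x$-stable. Since the graph has no loops, we then have
$xF_{k-1}\subset F_k$. Let $T(x)$ be the set of types of flags of $x$, and $N(x)$
its convex hull. Flag varieties being projective, the condition $\ba\in T(x)$ is
closed in $x$.

The flags of $x$ are stable under termwise sum and intersection, and
\begin{equation}\label{MOD}
\type(F+F')+\type(F\cap F')=\type F+\type F'.
\end{equation}
Hence $x$ has only one flag of type $\max T(x)$: if $F$ and $F'$ have this type,
then so does $F\cap F'$. We shall prove that the sets
\[
\Lambda_\ba=\{x\in\Lambda_V\mid \max T(x)=\ba\}
\]
are irreducible.

\subsection{}
We need a connectedness criterion for intersections of quadrics. Let
$\mu:E\to W$ be a homogeneous quadratic map between vector spaces, and let $\PP$
be the space of lines in $W^*$. For $[\lambda]\in\PP$, isotropy and orthogonality
in $E$ refer to the polar form of $\lambda\circ\mu$.

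\begin{lemma}\label{QUAD}
Let $U\subset E$ be open. Suppose given, for each $[\lambda]\in\PP$, an isotropic
subspace $Y_\lambda\subset E$ with $Y_\lambda^\perp\cap U=\emptyset$, and suppose
that the $Y_\lambda$ form a vector bundle on each stratum of a finite
stratification of $\PP$. Then $\mu$ is a submersion on $U$, and
$X=U\cap\mu^{-1}(0)$ is irreducible or empty.
\end{lemma}

\begin{proof}
We may assume $m=\dim W\ge1$. The critical points of $\lambda\circ\mu$ lie in
$Y_\lambda^\perp$, hence outside $U$. So $\mu$ is a submersion on $U$. As in the
Cayley trick, we introduce
\[
{\cal Q}=\{(x,[\lambda])\in U\times\PP\mid\lambda(\mu(x))=0\}.
\]
For the same reason, the projection $p:{\cal Q}\to\PP$ is smooth.

For $x\notin Y_\lambda^\perp$, the restriction of $\lambda\circ\mu$ to
$x+Y_\lambda$ is affine and not constant. Thus, over a stratum, $\cal Q$ is open
in an affine bundle over an open subset of the vector bundle with fibres
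$E/Y_\lambda$. Pull-back of Chow groups is surjective for open immersions and for
affine bundles. By the localization sequence and induction on the strata,
$p^*:CH^*(\PP)\to CH^*({\cal Q})$ is therefore surjective \cite[1.8, 1.9]{Fu}.
In particular the group $CH^{m-1}({\cal Q})$ is cyclic.

Let $X_1,\ldots,X_n$ be the connected components of the smooth variety $X$. The
$X_j\times\PP$ are disjoint smooth closed subvarieties of codimension $m-1$ in
$\cal Q$. Their normal bundle is the kernel of
$W\otimes{\cal O}\to{\cal O}(1)$, whose top Chern class has degree $(-1)^{m-1}$
on $\PP$. Choose $x_j\in X_j$. Restricting to $\{x_j\}\times\PP$ and taking the
degree gives a homomorphism $CH^{m-1}({\cal Q})\to\Z$. By the self-intersection
formula, it maps $[X_l\times\PP]$ to $(-1)^{m-1}\delta_{jl}$. These $n$ classes
are thus linearly independent, and $n\le1$.
\end{proof}

\subsection{}
Fix a flag $F$ of type $\ba$ in $V$, with stabilizer $G_F\subset G_V$. Let
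$E_F\subset E_V$ be the subspace of elements preserving $F$, and put
$X_\ba=\Lambda_\ba\cap E_F$.

\begin{proposition}\label{IRR}
If $\Lambda_\ba$ is not empty, then $X_\ba$ is smooth and irreducible, and
$\Lambda_\ba$ is irreducible of dimension $\frac12\dim E_V$.
\end{proposition}

\begin{proof}
Let $W$ be the space of graded endomorphisms of $V$ mapping each $F_{k-1}$ into
$F_k$. We apply Lemma~\ref{QUAD} to $\mu:E_F\to W$ and to the open set
$U=\{x\in E_F\mid\max T(x)=\ba\}$.

Through the trace, a non-zero linear form on $W$ is given by a graded
endomorphism $\lambda$ of $V$ which does not preserve $F$, taken modulo those
which do. Up to a scalar, the polar form of $\lambda\circ\mu$ is
\[
\beta(x,y)=\sum_h\varepsilon(h)\tr\big((\lambda x_h-x_h\lambda)\,y_{\bar h}\big).
\]
If the only non-zero component of $y$ is $y_{\bar h}=\xi(\cdot)\,v$, with
$v\in V_{h'}$ and $\xi\in V_{h''}^*$, this reads
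\begin{equation}\label{POLAR}
\varepsilon(h)\,\beta(x,y)=\xi(\lambda x_hv)-\xi(x_h\lambda v).
\end{equation}
Put $K_k=F_k\cap\lambda^{-1}(F_k)$ and $J_k=F_k+\lambda(F_k)$. Then $K$ and $J$
are flags, and $\lambda$ induces isomorphisms $F_k/K_k\simeq J_k/F_k$ between
spaces which are not all zero. Hence $\type K+\type J=2\ba$ and $\type K\ne\ba$.
One of these two types is therefore greater than $\ba$.

Suppose that $\type K>\ba$, and set
\[
Y_\lambda=\sum_k\{y\in E_V\mid y(F_k)=0,\ y(V)\subset K_k\}.
\]
The elements of $Y_\lambda$ preserve both $F$ and $K$. If $x\in E_F$, $v\in K_k$
and $\xi$ vanishes on $F_k$, the last term of (\ref{POLAR}) is zero. So
$Y_\lambda^\perp$ consists of the $x\in E_F$ with $\lambda xK_k\subset F_k$ for
all $k$, that is, of those which preserve $K$. It contains $Y_\lambda$ and does
not meet $U$.

If instead $\type J>\ba$, set
\[
Y_\lambda=\sum_k\{y\in E_V\mid y(J_k)=0,\ y(V)\subset F_k\}.
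\]
Its elements preserve $F$ and $J$. If $v\in F_k$ and $\xi$ vanishes on $J_k$, the
first term on the right of (\ref{POLAR}) is zero. So $Y_\lambda^\perp$ consists
of the $x\in E_F$ which preserve $J$. Again it contains $Y_\lambda$ and does not
meet $U$.

We stratify $\PP$ by $\type K$ and $\dim Y_\lambda$. By Lemma~\ref{QUAD},
$X_\ba$ is smooth and irreducible, of dimension $\dim E_F-\dim W$. The map
$G_V\times^{G_F}X_\ba\to\Lambda_\ba$ is bijective by \ref{FLAGS}. It remains to
note that $\dim G_V/G_F=\dim W$ and $\dim E_F=\frac12\dim E_V$.
\end{proof}

It follows that $x\in\Lambda_\ba$ is rigid if and only if its orbit is dense in
$\Lambda_\ba$, and that any two rigid modules in $\Lambda_\ba$ are isomorphic.

\section{Leading monomials of the dual canonical basis}\label{SECT3}

\subsection{}\label{FEIGIN}
In this paragraph $\g$ is only assumed symmetrizable. Writing
$|\ba|=\sum_ka_k\alpha_{i_k}$, we have
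\begin{equation}\label{SYM}
\chi(\ba,\ba')+\chi(\ba',\ba)=(|\ba|,|\ba'|).
\end{equation}
Consider the quantum torus with $\Q(q)$-basis $t^\ba\ (\ba\in\Z^r)$ and product
$t^\ba t^{\ba'}=q^{-\chi(\ba',\ba)}t^{\ba+\ba'}$. The elements $t_1,\ldots,t_r$
attached to the unit vectors satisfy
$t_kt_l=q^{(\alpha_{i_k},\alpha_{i_l})}t_lt_k$ for $k<l$. The map
\[
\Psi(u)=\sum_{\ba\in\N^r}(u,e^{(\ba)})\,t^\ba
\]
is Feigin's algebra homomorphism \cite{Be}. It is the iterated twisted coproduct
of $U_q(\n)$, followed in the $k$th factor by $e_i\mapsto\delta_{i,i_k}t_k$.
Therefore the convex hull $N(u)$ of $S(u)$ satisfies $N(u^n)=nN(u)$.

For $b\in\Bs$, the scalar $(b,e^{(\ba)})$ is a coefficient of the expansion of
$e^{(\ba)}$ on $\B$. It belongs to $\Z[q,q^{-1}]$ and is invariant under
$q\mapsto q^{-1}$.

\subsection{}\label{KNOWN}
Let $\g$ be symmetric again. We recall two known facts.

First, let ${\cal P}_b$ be the simple perverse sheaf attached to the element of
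$\B$ dual to $b$. Then $(b,e^{(\ba)})\in\N[q,q^{-1}]$ is the graded multiplicity
of ${\cal P}_b$ in Lusztig's complex of type $(\bi,\ba)$. Every point of the
singular support of this complex has a flag of type $\ba$ \cite[\S13]{L1}.
Moreover $Z_b\subset SS({\cal P}_b)$ \cite[Theorem 6.2.2]{KS}. Thus
\begin{equation}\label{SS}
S(b)\subset T(x)\quad\mbox{for all }x\in SS({\cal P}_b),
\mbox{ and in particular for all }x\in Z_b.
\end{equation}

Secondly, each module $x$ defines a linear form $\varphi_x$ on $U(\n)$, whose
value at $e^{(\ba)}$ is the Euler characteristic of the variety of flags of $x$
of type $\ba$ \cite[\S12]{L1}, \cite{L3}. As these values are integers for all
words, $\varphi_x$ is a $\Z$-linear combination of the specializations
$b|_{q=1}$.

\subsection{}
{\it Proof of Theorem~\ref{TH3}.}
Fix a weight $\nu$. Let $b_1,\ldots,b_m$ be the vectors of weight $\nu$ for which
a generic point $x_j$ of $Z_{b_j}$ has a flag. For the other vectors $S(b)$ is
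empty, by (\ref{SS}). Put $\ba_j=\max T(x_j)$. By Proposition~\ref{IRR},
$Z_{b_j}$ is the closure of $\Lambda_{\ba_j}$. So the $\ba_j$ are distinct, and
we may assume $\ba_1<\cdots<\ba_m$. Consider the integer matrices
\[
M=\big(\varphi_{x_j}(e^{(\ba_l)})\big)_{j,l},\qquad
M'=\big((b_j,e^{(\ba_l)})|_{q=1}\big)_{j,l}.
\]
Both are lower triangular, the second one by (\ref{SS}). The diagonal entries of
$M$ equal $1$, since $x_j$ has a unique flag of type $\ba_j$. By \ref{KNOWN},
$M=M''M'$ for some integer matrix $M''$. Hence the diagonal entries of $M'$ are
$\pm1$. Positivity and invariance under $q\mapsto q^{-1}$ now give
$(b_j,e^{(\ba_j)})=1$, so $\max S(b_j)=\ba_j$. This proves (i). Each vertex of
$N(x_j)$ is the maximum of $T(x_j)$ for some order, and therefore lies in
$S(b_j)$. Together with (\ref{SS}), this proves (ii). \qed

\medskip
By (i), leading monomials never cancel in a linear combination of basis vectors.
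Letting the order vary, we get
\begin{equation}\label{NEWT}
N(b)\subset N(u)\quad\mbox{whenever $b$ occurs in the expansion of $u$ on $\Bs$.}
\end{equation}
The same holds at $q=1$.

\section{Rigid modules}\label{SECT4}

In this section $\g$ is symmetric and $\Z^r$ is ordered lexicographically.

\subsection{}\label{SMALL}
If $x$ has a flag, it has a {\em smallest} one, the intersection of all of them,
and the type of this flag is $\max T(x)$. A flag $F$ of $x$ induces flags on any
submodule $y$ and on $x/y$, whose types add up to $\type F$. If both induced
flags are smallest, then so is $F$. If $F$ is smallest, then so is the flag
induced on $x/y$, because the preimage of any flag of $x/y$ meets $F$ in a flag
of $x$. In particular, smallest flags are compatible with direct sums. We write
$x^n$ for the sum of $n$ copies of $x$.

\subsection{}
For $y\in\Lambda_{V'}$ and $x\in\Lambda_V$, let $C(y,x)$ be the complex
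\[
\bigoplus_i\Hom(V'_i,V_i)\stackrel{\delta^0}{\longrightarrow}
\bigoplus_h\Hom(V'_{h'},V_{h''})\stackrel{\delta^1}{\longrightarrow}
\bigoplus_i\Hom(V'_i,V_i),
\]
where $\delta^0(f)_h=x_hf-fy_h$ and
$\delta^1(u)=\sum_h\varepsilon(h)(x_hu_{\bar h}+u_hy_{\bar h})$. Its cohomology
in degrees $0$ and $1$ is $\Hom(y,x)$ and $\Ext^1(y,x)$. Up to signs, the trace
identifies its dual with $C(x,y)$ \cite{CB2}.

Suppose that $y$ and $x$ are equipped with flags, of types $\ba'$ and $\ba$. We
define a subcomplex $C_F(y,x)$ by requiring the maps to send $F_kV'$ into $F_kV$
in degrees $0$ and $1$, and $F_{k-1}V'$ into $F_kV$ in degree $2$. In degree $1$
these two requirements are equivalent. Let $H^j_F(y,x)$ be its cohomology. The
dimensions $c^j(\ba',\ba)$ of its terms are
\[
c^0=\sum_{k\le l,\ i_k=i_l}a'_ka_l,\qquad
c^1=-\sum_{k<l,\ i_k\ne i_l}(\alpha_{i_k},\alpha_{i_l})\,a'_ka_l,\qquad
c^2=\sum_{k<l,\ i_k=i_l}a'_ka_l.
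\]
So its Euler characteristic is $\chi(\ba',\ba)$. Note also that
$\dim X_\ba=(c^1-c^2)(\ba,\ba)$. The orthogonal of $C_F(y,x)$ for the trace is
$C_F(x,y)$, whence
\begin{equation}\label{DUAL}
H^2_F(y,x)^*\simeq H^0\big(C(x,y)/C_F(x,y)\big).
\end{equation}

\begin{lemma}\label{HER}
If $x$ carries its smallest flag and $y$ an arbitrary flag, then
$H^2_F(y,x)=0$, $H^0_F(x,y)=\Hom(x,y)$, and $H^1_F(x,y)$ embeds in $\Ext^1(x,y)$.
\end{lemma}

\begin{proof}
Let $f:V\to V'$ be a graded map with $\delta^0f\in C^1_F(x,y)$. The subspaces
$F_kV\cap f^{-1}(F_kV')$ are $x$-stable and form a flag. By minimality they equal
$F_kV$, so $f\in C^0_F(x,y)$. Thus the right-hand side of (\ref{DUAL}) is zero.
The last two assertions follow from the long exact sequence of cohomology.
\end{proof}

\subsection{}
From now until the end of \ref{CRIT}, the word is of the form $\bi=\bj\bj$, and
$\bs\in\N^r$ is supported on the first copy of $\bj$, with $X_\bs\ne\emptyset$.
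Then $X_{m\bs}\ne\emptyset$ for all $m\ge1$. We say that $y\in X_\bs$ is
{\em sharp} if
\[
\chi(\ba,\bs)<\chi(\bs,\bs)\quad\mbox{for all }\ba\in T(y)\setminus\{\bs\}.
\]
This is an open condition on $y$. An injective map between spaces with flags is
{\em strict} if the flag of the source is the preimage of the flag of the target.

The next dimension count is modelled on one of Crawley-Boevey for quivers without
relations \cite{CB1}. See \cite{Fe} for a counterpart of (i) in terms of general
presentations.

\begin{proposition}\label{COUNT}
Let $y\in\Lambda_{V'}$ have a flag for the word $\bj$, and put
$c=(\sum_i\dim V'_i)^2$.
\begin{itemize}
\item[\rm(i)] For generic $x\in X_{m\bs}$, we have
$\dim\Hom(y,x)\le c+m\max_{\ba\in T(y)}\chi(\ba,\bs)$.
\item[\rm(ii)] If $y\in X_\bs$ is sharp and $m>c$, then for generic
$x\in X_{m\bs}$ there is a strict embedding of modules $y\to x$, and
$H^1_F(y,x)=0$.
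\end{itemize}
\end{proposition}

\begin{proof}
Let ${\cal H}=\{(x,f)\mid x\in X_{m\bs},\ f\in\Hom(y,x)\}$. The chain
$F'=f^{-1}(F)$ induces a flag of $y/\ker f$. Let ${\cal H}_\ba$ be the subset of
$\cal H$ where this flag has type $\ba$. We bound its dimension by choosing
successively $F'$, $f$ and $x$.

The chain $F'$ lies in a homogeneous space of $G_{V'}$, of dimension at most $c$.
Given $F'$, the map $f$ lies in a vector space of dimension $c^0(\ba,m\bs)$.
Given $f$, the $x\in E_F$ with $xf=fy$ form, if there are any, an affine space of
dimension $c^1(m\bs-\ba,m\bs)$. On this space $\mu(x)$ vanishes on $f(V')$, so
$\mu$ takes its values in a vector space of dimension $c^2(m\bs-\ba,m\bs)$. At a
point $x$ of $X_{m\bs}$, the differential of this restriction of $\mu$ is the map
$\delta^1$ of $C_F(x/f(y),x)$, which is surjective by Lemma~\ref{HER}. Hence
\begin{equation}\label{DIM}
\dim{\cal H}_\ba\le c+c^0(\ba,m\bs)+(c^1-c^2)(m\bs-\ba,m\bs)
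=c+\dim X_{m\bs}+m\chi(\ba,\bs).
\end{equation}

If ${\cal H}_\ba$ is not empty, $\ba$ is supported on the first copy of $\bj$.
The submodule $\ker f$ has a flag for $\bj$, which we may place on the second
copy. We obtain an element $\ba+\ba'$ of $T(y)$ with $\ba'$ supported on the
second copy, so that $\chi(\ba+\ba',\bs)=\chi(\ba,\bs)$. Over the open subset of
$X_{m\bs}$ where $\dim\Hom(y,x)$ is minimal, $\cal H$ is a vector bundle
${\cal H}^\circ$. Comparing its dimension with (\ref{DIM}) gives (i).

In case (ii), Lemma~\ref{HER} shows that the rank of ${\cal H}^\circ$ is
$m\chi(\bs,\bs)+\dim H^1_F(y,x)$. For $\ba\ne\bs$, sharpness gives
$\chi(\ba,\bs)\le\chi(\bs,\bs)-1$, so $\dim{\cal H}_\ba<\dim{\cal H}^\circ$. A
generic point of ${\cal H}^\circ$ therefore lies in ${\cal H}_\bs$. On
${\cal H}_\bs$ the map $f$ is injective and $F'$ is the smallest flag of $y$.
Thus $f$ is strict, and the term $c$ can be dropped from (\ref{DIM}). This forces
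$H^1_F(y,x)=0$.
\end{proof}

\subsection{}\label{CRIT}
We can now characterize rigid components.

\begin{proposition}\label{SHARP}
A rigid module in $X_\bs$ is sharp. Conversely, if $X_\bs$ contains a sharp
module, then it contains a rigid module.
\end{proposition}

\begin{proof}
Let $x\in X_\bs$ be rigid, and let $x'$ be the same module with another flag, of
type $\ba$. The identity $x'\to x$ does not respect the flags, so
$H^2_F(x,x')\ne0$ by (\ref{DUAL}). Lemma~\ref{HER} then gives
\[
\chi(\bs,\ba)=\dim\End(x)+\dim H^2_F(x,x')>\dim\End(x)=\chi(\bs,\bs).
\]
By (\ref{SYM}), this means that $\chi(\ba,\bs)<\chi(\bs,\bs)$.

Conversely, let $x\in X_\bs$ be sharp. We first show that $X_{n\bs}$ contains a
rigid module for every large $n$. By Proposition~\ref{COUNT}, there is
$z\in X_{n\bs}$ with $H^1_F(x,z)=0$, hence with $H^1_F(x^n,z)=0$. Taking sums of
copies of $x^n$, and using semicontinuity and irreducibility, we get for every
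$m\ge2$
\begin{equation}\label{VAN}
H^1_F(y',y)=0\quad\mbox{for generic }(y,y')\in X_{n\bs}\times X_{(m-1)n\bs}.
\end{equation}
Every element of $T(x^n)$ is a sum of $n$ elements of $T(x)$. So $x^n$ is sharp,
and a generic point of $X_{n\bs}$ is sharp too.

Fix a large $m$, and a strict inclusion $V'\subset V$ of spaces with flags of
types $n\bs$ and $mn\bs$. Let $\Sigma$ be the set of $z\in X_{mn\bs}$ which
preserve $V'$ and whose restriction $y$ to $V'$ lies in $X_{n\bs}$. By
\ref{SMALL}, $z\mapsto(y,z/y)$ maps $\Sigma$ to $X_{n\bs}\times X_{(m-1)n\bs}$.
After splitting the inclusion compatibly with the flags, the fibre over $(y,y')$
is the space of $1$-cocycles of $C_F(y',y)$. As $H^2_F(y',y)=0$, these fibres
have constant dimension. So $\Sigma$ is a vector bundle, and is irreducible. By
(\ref{VAN}), $z\simeq y\oplus z/y$ on a dense open subset of $\Sigma$.

The connected group $G_F\subset G_V$ acts transitively on the strict linear
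embeddings of $V'$ in $V$. Proposition~\ref{COUNT}(ii), applied to $n\bs$, thus
shows that the map
\[
G_F\times\Sigma\longrightarrow X_{n\bs}\times X_{mn\bs},\qquad
(g,z)\mapsto(z|_{V'},\,g\cdot z)
\]
is dominant. Hence, for a generic pair $(y,z)$ in the target, $y$ is isomorphic
to a direct summand of $z$. Now fix a generic $z$. It has finitely many direct
summands up to isomorphism, so one isomorphism class is dense in $X_{n\bs}$. This
is the class of a rigid module $y_n$.

Finally, $y_n^{\,n+1}$ and $y_{n+1}^{\,n}$ are rigid modules in
$\Lambda_{n(n+1)\bs}$, so they are isomorphic. By the Krull-Schmidt theorem,
$y_n\simeq x_0^n$ for some module $x_0$. Then $x_0$ is rigid and its smallest
flag has type $\bs$.
\end{proof}

\subsection{}
The polytope of a rigid module has the following minimality property.

\begin{proposition}\label{MIN}
Let $x,y$ be modules of dimension $\nu$, and let $\bi$ be long for $\nu$. If $x$
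is rigid and $N(y)\subset N(x)$, then $y$ lies in the closure of the orbit of $x$.
\end{proposition}

\begin{proof}
Write $\bi=\bj\bj$. A composition series of $x$ or $y$ gives a flag for $\bj$, so
the preceding results apply to $\bs=\max T(x)$. The orbit of $x^m$ is dense in
$\Lambda_{m\bs}$. Letting $m\to\infty$ in Proposition~\ref{COUNT}(i), we find
\[
\dim\Hom(y,x)\le\max_{\ba\in T(y)}\chi(\ba,\bs).
\]
Since $x$ is sharp, the maximum of $\chi(\cdot,\bs)$ on $N(x)$ is
$\chi(\bs,\bs)=(\nu,\nu)/2$, and it is attained only at $\bs$. Therefore
$\dim\Hom(y,x)\le(\nu,\nu)/2$, with strict inequality unless $\bs\in T(y)$.

The dual modules, obtained by transposing all maps, satisfy our hypotheses for
the reversed word. Hence also $\dim\Hom(x,y)\le(\nu,\nu)/2$. By (\ref{CB}),
neither inequality can be strict, so $\bs\in T(y)$. As $N(y)\subset N(x)$, we
have $\bs=\max T(y)$. Thus $y$ belongs to $\Lambda_\bs$, in which the orbit of
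$x$ is dense.
\end{proof}

\section{Real vectors and their powers}\label{SECT5}

\subsection{}
Let $\g$ be symmetrizable and $\bi$ an arbitrary word. We keep the lexicographic
order. Let $A\subset\Q(q)$ be the ring of functions regular at $q=0$, and put
$q_k=q^{(\alpha_{i_k},\alpha_{i_k})/2}$. In the quantum torus of \ref{FEIGIN},
define $w_k$, $\eta_k$ and $R_\ba\ (\ba\in\N^r)$ by
\[
w_k=\sum_{l\ge k,\ i_l=i_k}t_l=(1+\eta_k)\,t_k,\qquad
R_\ba=\prod_{k=1}^r\ \prod_{j=0}^{a_k-1}(1+q_k^{2j}\eta_k),
\]
with $k$ increasing from left to right. The exponents occurring in $R_\ba-1$ are
lexicographically negative. We have $t_k\eta_k=q_k^2\eta_kt_k$, and $t_k$
commutes with $\eta_l$ for $l>k$. Since $[m]!\in q^{-m(m-1)/2}(1+qA)$, the divided
powers of the $w_k$ satisfy
\begin{equation}\label{W}
w_1^{(a_1)}\cdots w_r^{(a_r)}\in(1+qA)\,R_\ba t^\ba.
\end{equation}

\begin{lemma}\label{LAT}
Let $b\in\Bs$ with $S(b)\ne\emptyset$, and $\bs=\max S(b)$. Then
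$(b,e^{(\bs)})=1$ and
\[
\Psi(b)=R_\bs t^\bs+\sum_{\ba\in\N^r,\ \ba<\bs}\gamma_\ba R_\ba t^\ba,
\qquad\gamma_\ba\in qA.
\]
\end{lemma}

\begin{proof}
We use the following facts from \cite{K}. The crystal lattice $L$ is the $A$-span
of $\B$ and also of $\Bs$, and these two bases have the same image $B(\infty)$ in
$L/qL$. Let $u\in L$ be homogeneous with image in $B(\infty)\cup\{0\}$. For
$i\in I$, write $u=\sum_me_i^{(m)}u_m$ with $u_m$ orthogonal to $e_iU_q(\n)$. If
$u\in qL$, all the $u_m$ lie in $qL$. Otherwise one of them has image in
$B(\infty)$ and the others lie in $qL$.

Let $\Psi_k$ be Feigin's homomorphism for the word $(i_k,\ldots,i_r)$. Taking
$i=i_k$, we get $\Psi_k(u)=\sum_mw_k^{(m)}\Psi_{k+1}(u_m)$. By descending
induction on $k$ and (\ref{W}), it follows that
$\Psi(b)=\sum\gamma_\ba R_\ba t^\ba$, where the $\gamma_\ba$ lie in $qA$ with at
most one exception, which lies in $1+qA$. By triangularity, $\gamma_\ba=0$ for
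$\ba>\bs$, and $\gamma_\bs=(b,e^{(\bs)})$. This non-zero Laurent polynomial is
invariant under $q\mapsto q^{-1}$. So it is the exception, and it equals $1$.
\end{proof}

\subsection{}
We apply this lemma to high powers of $b$. In symmetric type, inequalities
similar to the following one can be drawn from the $R$-matrix estimates of
\cite[\S4]{KKKO2}. The argument below applies to all types.

\begin{proposition}\label{POW}
Let $b$ and $\bs$ be as in Lemma~\ref{LAT}. If $b^n\in q^\Z\Bs$ for all $n$, then
$\chi(\ba,\bs)<\chi(\bs,\bs)$ for all $\ba\in S(b)\setminus\{\bs\}$.
\end{proposition}

\begin{proof}
Let $D\subset\Z^r$ be the monoid generated by $S(b)-\bs$ and by the exponents
occurring in the $\eta_k$. Write $\bd'\prec\bd$ if $\bd-\bd'\in D\setminus\{0\}$.
The non-zero generators are finite in number and lexicographically negative, so
some linear form is positive on all of them. Each element of $D$ therefore has
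finitely many predecessors in $D$.

For $\bd\in D$ we have $|\bd|=0$, and we put
$\ell(\bd)=\chi(\bs,\bd)=-\chi(\bd,\bs)$. Then
\[
t^{n\bs+\bd}=q^{n\ell(\bd)}t^\bd t^{n\bs},\qquad
t^\bs t^\bd=q^{2\ell(\bd)}t^\bd t^\bs .
\]
Write $\Psi(b)=\sum_\bd c_\bd\,t^{\bs+\bd}$. We must show that $\ell(\bd)>0$
whenever $\bd\ne0$ and $c_\bd\ne0$.

Let $b_n\in\Bs$ be proportional to $b^n$, and write
$\Psi(b_n)=\Phi_nt^{n\bs}$ with $\Phi_n=\sum_\bd\Phi_{n,\bd}\,t^\bd$. As $\Psi$
is multiplicative and $\Phi_{n,0}=1$, we have
\begin{equation}\label{REC}
\Phi_{n+1}=\Phi_n\sum_{\bd\in D}c_\bd\,q^{(2n+1)\ell(\bd)}\,t^\bd .
\end{equation}
On the other hand, Lemma~\ref{LAT} gives
\begin{equation}\label{G}
\Phi_n=\sum_{\bd\in D}G_{n,\bd}\,R_{n\bs+\bd}\,t^\bd,\qquad
G_{n,\bd}\in q^{n\ell(\bd)+1}A\quad(\bd\ne0).
\end{equation}
Only elements of $D$ occur here, by triangularity, and we set $G_{n,\bd}=0$ if
$n\bs+\bd\notin\N^r$.

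We now take limits in $\Q((q))$ as $n\to\infty$. For fixed $\bd$, the condition
$n\bs+\bd\in\N^r$ is eventually independent of $n$. When it holds, each
coordinate of $n\bs+\bd$ is constant or tends to $+\infty$, so each coefficient
of $R_{n\bs+\bd}$ converges.

Suppose the claim is false, and take $\bd\ne0$ minimal for $\prec$ such that
$c_\bd\ne0$ and $\ell=\ell(\bd)\le0$. For $0\prec\bd'\prec\bd$, the sequence
$c_{\bd'}q^{(2n+1)\ell(\bd')}$ tends to $0$. By (\ref{REC}) and induction on
$\bd'$, the sequence $\Phi_{n,\bd'}$ converges for every $\bd'\prec\bd$, and
\[
\Phi_{n+1,\bd}-\Phi_{n,\bd}=c_\bd\,q^{(2n+1)\ell}+o(1).
\]
By (\ref{G}) and a second induction, $G_{n,\bd'}$ converges for $\bd'\prec\bd$,
and so does $\Phi_{n,\bd}-G_{n,\bd}$. Therefore
\[
G_{n+1,\bd}-G_{n,\bd}=c_\bd\,q^{(2n+1)\ell}+o(1).
\]
Since $c_\bd$ is non-zero and invariant under $q\mapsto q^{-1}$, the right-hand
side has valuation at most $(2n+1)\ell$ for large $n$. By (\ref{G}), the
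left-hand side has valuation at least $(n+1)\ell+1$. As $\ell\le0$, this is a
contradiction.
\end{proof}

\begin{remark}
Leclerc's vector of type $G_2$ \cite[2.3]{Le} has weight $2\alpha_1+\alpha_2$,
with $\alpha_1$ short, and is orthogonal to $e_1^2e_2$ and $e_2e_1^2$. For
$\bi=(1,2,1,2,1)$ we get $\bs=(1,1,1,0,0)$, and $\ba=(0,0,1,1,1)$ lies in $S(b)$.
Here $\chi(\ba,\bs)=1=\chi(\bs,\bs)$, so the failure of (a) is visible without
computing any product.
\end{remark}

\subsection{}\label{PSYM}
{\it Proof of Theorems~\ref{TH1} and~\ref{TH2} for symmetric $\g$.}
As $\chi(\bs,\bs)=(\nu,\nu)/2$, Proposition~\ref{POW} shows that (a) implies (b).

Assume (b), and let $x$ be generic in $Z_b$. By Theorem~\ref{TH3}, $N(x)=N(b)$,
so $\bs$ is the type of the smallest flag of $x$. It is supported on the first
half of the long word $\bi$, and $x$ is sharp. By Proposition~\ref{SHARP}, the
closure $Z_b$ of $\Lambda_\bs$ contains a rigid module. This is (c).

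Assume (c), and let $x\in Z_b$ be rigid. Choose a word which is long for $n\nu$.
Let $b'\in\Bs$ occur in $b^n$, and let $y$ be generic in $Z_{b'}$. By
Theorem~\ref{TH3} and (\ref{NEWT}),
\[
N(y)=N(b')\subset N(b^n)=nN(x)\subset N(x^n).
\]
Proposition~\ref{MIN} shows that $Z_{b'}$ is the closure of the orbit of $x^n$.
So only one $b'$ occurs. Its coefficient is a power of $q$, as one sees by
comparing the leading terms of $\Psi(b)^n$ and $\Psi(b')$. This is (a).

Finally, $\Bs$ is the basis of self-dual simple modules over the symmetric quiver
Hecke algebras of $\g$ in characteristic $0$ \cite{VV}. If the convolution square
of such a module is simple, then all its convolution powers are simple
\cite[\S3]{KKKO1}. Hence $b$ is real if and only if it satisfies (a), and
Theorem~\ref{TH1} follows. \qed

\subsection{}\label{FOLD}
Now let $\g$ be symmetrizable. We use Lusztig's description of $\B$
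\cite[Chapters 12--14]{L2}. There is a symmetric Kac-Moody algebra $\tilde\g$
with an admissible graph automorphism $\sigma$ whose set of vertex orbits is $I$.
The root $\alpha_i$ is the sum of the mutually orthogonal simple roots in the
orbit $i$. There is a bijection $b\mapsto\tilde b$ from $\Bs$ to the set of
$\sigma$-fixed vectors of the dual canonical basis for $\tilde\g$, and we put
$Z_b=Z_{\tilde b}$.

Replace each letter $i_k$ of $\bi$ by a block listing the elements of this orbit,
and repeat $a_k$ along the block. This gives a word $\tilde\bi$ and a map
$\ba\mapsto\tilde\ba$ which preserves $\chi$ and the lexicographic order. The
automorphism $\sigma$ permutes the coordinates in each block. This action
preserves $\chi$ and $S(\tilde b)$, and its fixed points are the $\tilde\ba$.

The scalars $(b,e^{(\ba)})$ and the structure constants of $\Bs$ are obtained
from their counterparts for $\tilde\g$ by replacing the dimension of each graded
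multiplicity space with the trace of an automorphism of it. We need only two
consequences:
\begin{itemize}
\item[(F1)] $(b,e^{(\ba)})$ is zero if $(\tilde b,e^{(\tilde\ba)})=0$, and is
non-zero if $(\tilde b,e^{(\tilde\ba)})=1$;
\item[(F2)] if $b'$ occurs in $b^n$, then $\tilde b'$ occurs in $\tilde b^n$.
\end{itemize}

\noindent{\it Proof of Theorem~\ref{TH2} in general.}
Again (a) implies (b) by Proposition~\ref{POW}. If (c) holds, then by \ref{PSYM}
and (F2) a single basis vector occurs in $b^n$. Its coefficient is a power of $q$
by Lemma~\ref{LAT}, so (a) holds.

Assume (b), and let $x$ be generic in $Z_b$. Let $\theta$ be a $\sigma$-invariant
linear form on the types for $\tilde\bi$. By (\ref{MOD}), the flags of $x$ which
maximize $\theta$ are stable under sum and intersection, so there is a smallest
and a largest one among them. These two are singled out by respectively
minimizing and maximizing $\sum_k\dim_{\mathbb C}F_k$, where $k$ runs over the
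ends of the blocks. This sum is a $\sigma$-invariant linear function of the type.
The types of the two flags are therefore $\sigma$-fixed vertices of the
$\sigma$-stable polytope $N(x)=N(\tilde b)$. By Theorem~\ref{TH3} and (F1), they
are of the form $\tilde\ba$ with $\ba\in S(b)$.

Taking $\theta=0$ and using (F1), we see that the smallest flag of $x$ has type
$\tilde\bs$. As $\bi$ is long, some element of $S(b)$ is supported on its first
half. So $x$ has a flag for the first half of $\tilde\bi$, and $\tilde\bs$ is
supported there. Next take $\theta=\chi(\cdot,\tilde\bs)$. The largest flag
maximizing $\theta$ has type $\tilde\ba$, with $\ba\in S(b)$ and
$\chi(\ba,\bs)\ge\chi(\bs,\bs)$. By (b), $\ba=\bs$. Thus the smallest flag of $x$
is the only one which maximizes $\theta$, that is, $x$ is sharp.
Proposition~\ref{SHARP} gives (c). \qed

\section{Applications to semicanonical bases and affine Hecke algebras}
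\label{SECT6}

\subsection{}
Let $\g$ be symmetric. For rigid $x$, the form $\varphi_x$ belongs to the dual of
Lusztig's semicanonical basis \cite{L3}. The first assertion below is the open
orbit conjecture of Geiss, Leclerc and Schr\"oer \cite[\S18]{GLS}. The second was
proved in type $A$ by Droschl \cite[Theorem 4.2]{D}.

\begin{corollary}
Let $x\in Z_b$ be rigid. Then $\varphi_x=b|_{q=1}$. Moreover, $Z_b$ is not
contained in $SS({\cal P}_{b'})$ for any $b'\ne b$.
\end{corollary}

\begin{proof}
Choose a long word. If $b'$ occurs in $\varphi_x$, or if
$x\in SS({\cal P}_{b'})$, then $N(b')\subset N(x)$ by (\ref{NEWT}) or (\ref{SS})
respectively. Theorem~\ref{TH3} and Proposition~\ref{MIN} then give $b'=b$.
Finally, $\varphi_x$ and $b|_{q=1}$ both take the value $1$ at $e^{(\bs)}$, where
$\bs=\max T(x)$.
\end{proof}

\begin{remark}
Leclerc asked how imaginary vectors are related to reducible singular supports
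\cite[Remark 1]{Le}. With Theorem~\ref{TH1}, the corollary gives one answer: if
$Z_b\subset SS({\cal P}_{b'})$ for some $b'\ne b$, then $b$ is imaginary.
\end{remark}

\subsection{}
Let $H_m(t)$ be the affine Hecke algebra of $GL_m$, with $t$ not a root of unity.
A multisegment $\bf m$ of degree $m$ labels a simple $H_m(t)$-module $M$, whose
class is the specialization of a vector $b\in\Bs$ of type $A$ (see
\cite[\S4]{Le}). It also labels an orbit of representations of the equioriented
quiver, and $Z_b$ is the closure of the conormal bundle of this orbit. The
structure constants of $\Bs$ being positive, the induction square $M\odot M$ is
simple exactly when $b$ is real. For $N>2m$, quantum affine Schur-Weyl duality
\cite{CP} sends $M$ to a simple $U_q(\widehat{\mathfrak{sl}}_N)$-module $V$. It
sends $M\odot M$ to $V\otimes V$ and preserves its length. Theorem~\ref{TH1} thus
yields the following.

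\begin{corollary}
The following are equivalent: $M\odot M$ is simple; $V\otimes V$ is simple; the
conormal bundle of the orbit labelled by $\bf m$ contains an open orbit.
\end{corollary}

The same structure constants govern parabolic induction for general linear groups
over a non-archimedean local field. If $\pi$ is the irreducible representation
attached to $\bf m$, then $\pi\times\pi$ is irreducible if and only if $Z_b$ is
rigid, which is Conjecture~1.1 of \cite{LM1}. Consequently, Droschl's formulas
for the socle of $\pi\times\pi'$ and for the order of the pole of the
intertwining operator \cite[Theorem 1]{D}, which assume $Z_b$ rigid, hold
whenever $\pi\times\pi$ is irreducible.

\end{document}
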